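\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm,enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Uniform and coarse classification of $C(K)$-spaces.]{Uniform and coarse classification of separable $C(K)$-spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we classify the separable $C(K)$-spaces up to uniform homeomorphism and up to coarse equivalence. We show that $C(\omega^\omega)$ is uniformly homeomorphic to $C[0,1]$, and that the moduli of continuity of the homeomorphism and of its inverse can be taken as close to linear as one wishes. It follows that the infinite dimensional separable $C(K)$-spaces form exactly two classes, that of $c_0$ and that of $C[0,1]$, and that the alternating Banach-Saks property is a complete invariant for them. We also obtain a general criterion for a Banach space to absorb a direct summand up to uniform homeomorphism.
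\end{abstract}

\maketitle

\section{Introduction.}\label{secintro}

This paper is about the nonlinear classification of spaces of continuous functions. For a map $f:X\to Y$ between Banach spaces and $t>0$, write
$$\omega_f(t)=\sup\{\|f(x)-f(y)\|\mid \|x-y\|\leq t\}.$$
A bijection $f$ is a \emph{uniform homeomorphism} if $\omega_f(t)$ and $\omega_{f^{-1}}(t)$ tend to $0$ with $t$. The spaces $X$ and $Y$ are \emph{coarsely equivalent} if there are maps $f:X\to Y$ and $g:Y\to X$ such that $\omega_f$ and $\omega_g$ take finite values, and $g\circ f$ and $f\circ g$ are at bounded distance from the identity maps. Uniformly homeomorphic Banach spaces are coarsely equivalent.

The linear classification of the spaces $C(K)$, for $K$ an infinite compact metric space, is due to C. Bessaga and A. Pe\l czy\'nski \cite{BP} and to A. Milutin \cite{Mi}. There are $\aleph_1$ isomorphism classes. The first is that of $c_0$, the second is that of $C(\omega^\omega)=C([0,\omega^\omega])$, and the last is that of $C[0,1]$. Nonlinear embeddings do not distinguish these spaces, since all of them Lipschitz embed into $c_0$ (see \cite{Ah}). For nonlinear equivalences, one has the following problem.

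\begin{problem}\label{mainproblem}
Which separable $C(K)$-spaces are uniformly homeomorphic (resp. coarsely equivalent) to each other? In particular:
\begin{enumerate}[(i)]
\item Must two uniformly homeomorphic separable $C(K)$-spaces be linearly isomorphic?
\item Is $C(\omega^\omega)$ uniformly homeomorphic to $C[0,1]$?
\end{enumerate}
\end{problem}

The first step was taken by W. Johnson, J. Lindenstrauss and G. Schechtman, who proved that a $C(K)$-space which is uniformly homeomorphic to $c_0$ is isomorphic to $c_0$ (see \cite{JLS}, Theorem 3.1). G. Godefroy, N. Kalton and G. Lancien later showed that having Szlenk index at most $\omega$ is a uniform invariant (see \cite{GKL}, Section 5), which again singles out $c_0$. A. Proch\'azka and L. S\'anchez-Gonz\'alez found a countable metric space which embeds into no Asplund space with distortion less than $2$ (see \cite{PS}), so $C[0,1]$ has no such embedding into $C(K)$ for countable $K$. In the other direction, M. Ribe showed that separability of the dual is not a uniform invariant (see \cite{R}), but his examples are sums of $L_p$-spaces. As far as we know, Problem \ref{mainproblem} was not decided for any pair of non-isomorphic spaces from which $c_0$ is absent.

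One of our estimates has a parallel in the work of B. M. Braga \cite{Br}, which builds on that of N. Kalton and N. Randrianarivony \cite{KR}. There, a space is tested on signed sums of $k$ vectors, with $k$ fixed before the vectors are chosen. If such sums can be large in $X$ and must be small in $Y$, then $X$ does not coarse Lipschitz embed into $Y$, under suitable hypotheses on $Y$. This is how Banach-Saks properties become nonlinear obstructions (see \cite{Br}, Theorem 1.3 and Section 4). Similar sums appear here in the opposite role. For each fixed $k$, we map $C[0,1]$ into $C(\omega^\omega)$, with Lipschitz constant independent of $k$, so that no signed sum of $k$ vectors collapses. We then show that this is enough to build a homeomorphism.

Let us state the results and describe the plan of the paper. Background material is collected in Section \ref{secback}. Call $\varphi:(0,\infty)\to[1,\infty)$ a \emph{gauge} if it is nonincreasing and unbounded. Our main result is the following.

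\begin{thm}\label{main}
The spaces $C(\omega^\omega)$ and $C[0,1]$ are uniformly homeomorphic. More precisely, there is $C>0$ such that, for every gauge $\varphi$, there is a bijection $f:C(\omega^\omega)\to C[0,1]$ with
$$\max\{\omega_f(t),\omega_{f^{-1}}(t)\}\leq Ct\varphi(t),\ \ \text{ for all }\ \ t>0.$$
\end{thm}

One cannot take $\varphi$ bounded. Indeed, $C(\omega^\omega)$ has separable dual, $C[0,1]$ does not, and this property is preserved by Lipschitz equivalences (see \cite{BJLPS}).

Theorem \ref{main} leads to a complete solution of Problem \ref{mainproblem}. Below, $K^{(\omega)}$ is the Cantor-Bendixson derivative of $K$ of order $\omega$.

\begin{thm}\label{classification}
Let $K$ and $L$ be infinite compact metric spaces. The following are equivalent.
\begin{enumerate}[(i)]
\item $C(K)$ and $C(L)$ are uniformly homeomorphic.
\item $C(K)$ and $C(L)$ are coarsely equivalent.
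\item $C(K)$ and $C(L)$ both have, or both fail, the alternating Banach-Saks property.
\item $K^{(\omega)}$ and $L^{(\omega)}$ are both empty or both nonempty.
\end{enumerate}
Thus there are exactly two classes, represented by $c_0$ and by $C[0,1]$.
\end{thm}

\begin{cor}\label{corabsorb}
If a Banach space $E$ contains a complemented copy of $C(\omega^\omega)$, then $E$ is uniformly homeomorphic to $E\oplus C[0,1]$.
\end{cor}

The proof of Theorem \ref{main} passes through a nonlinear version of complementation. Let $\Lambda\geq1$ and $\eps>0$. A \emph{$(\Lambda,\eps)$-splitting of $X$ in $Y$} is a pair of positively homogeneous $\Lambda$-Lipschitz maps $\sigma:X\to Y$ and $\pi:Y\to X$ such that
\begin{equation}\label{splitting}
\|\pi(y+\sigma(x))-\pi(y)-x\|\leq\eps(\|x\|+\|y\|),
\end{equation}
for all $x\in X$ and all $y\in Y$. In Section \ref{secchains}, we obtain such pairs for spaces of continuous functions from an estimate on signed sums (see Lemma \ref{sums} and Proposition \ref{propsplit}). In Section \ref{secabsorb}, we prove the following general result.

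\begin{thm}\label{absorb}
For each $\Lambda\geq 1$ there is $C>0$ with the following property. Let $X$ and $Y$ be Banach spaces, and assume that $X$ has a $(\Lambda,\eps)$-splitting in $Y$ for every $\eps>0$. Then, for every gauge $\varphi$, there is a bijection $H:X\oplus c_0(Y)\to c_0(Y)$ with
$$\max\{\omega_H(t),\omega_{H^{-1}}(t)\}\leq Ct\varphi(t),\ \ \text{ for all }\ \ t>0.$$
In particular, $X\oplus c_0(Y)$ is uniformly homeomorphic to $c_0(Y)$.
\end{thm}

Sections \ref{secchains} and \ref{secabsorb} use no outside results, but several of their devices are borrowed. The functions $p_n$ in Proposition \ref{propsplit} are modeled on McShane's extension formula \cite{Mc}. Averaging them over $n$ is an idea from the renorming theorems in \cite{GKL}, Section 4. The gluing along spheres in Lemma \ref{gluing} is Ribe's method \cite{R}, as developed in \cite{AL} and \cite{K}. The shift in the proof of Theorem \ref{absorb} is a nonlinear form of Pe\l czy\'nski's decomposition method. Theorem \ref{main}, Theorem \ref{classification} and Corollary \ref{corabsorb} are deduced in Section \ref{secclass}.

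\section{Notation and background.}\label{secback}

\subsection{Basic definitions.}
All Banach spaces are real, and $\N=\{1,2,\ldots\}$. We write $B_X$ for the closed unit ball of $X$, and $X\cong Y$ when $X$ and $Y$ are linearly isomorphic. Direct sums carry the maximum norm, and $c_0(Y)$ is the space of null sequences in $Y$ with the supremum norm. Note that $c_0(c_0(Y))$ is isometric to $c_0(Y)$. A map $f$ is \emph{positively homogeneous} if $f(\lambda x)=\lambda f(x)$ for all $\lambda\geq0$. Such a map vanishes at $0$.

\subsection{Spaces of continuous functions.}\label{subCK}
Let $\Delta=\{-1,1\}^\N$ be the Cantor group, and let $\one$ be its identity. We use three classical theorems (see \cite{Ro} for an exposition). A countable compact metric space whose derivative of order $\alpha\geq 1$ has exactly $n$ points, $n\in\N$, is homeomorphic to $[0,\omega^\alpha n]$ (see \cite{MS}). If $\omega\leq\alpha\leq\beta<\omega_1$, then $C([0,\alpha])\cong C([0,\beta])$ if and only if $\beta<\alpha^\omega$ (see \cite{BP}). If $K$ is an uncountable compact metric space, then $C(K)\cong C[0,1]$ (see \cite{Mi}). Since $C(K)\oplus C(L)$ is the space of continuous functions on the disjoint union of $K$ and $L$, these theorems give the following.

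\begin{prop}\label{linear}
Let $K$ be an infinite compact metric space.
\begin{enumerate}[(i)]
\item If $K^{(\omega)}=\emptyset$, then $C(K)\cong c_0$.
\item If $K^{(\omega)}\neq\emptyset$, then $C(K)\cong C(K)\oplus C(\omega^\omega)$.
\item $C(K)\oplus C(\Delta)\cong C(K)\oplus C[0,1]\cong C[0,1]$.
\end{enumerate}
\end{prop}

\subsection{Asymptotic smoothness and the alternating Banach-Saks property.}
A Banach space has the \emph{alternating Banach-Saks property} if each bounded sequence $(x_n)_{n=1}^\infty$ in it admits a subsequence $(x_{n_j})_{j=1}^\infty$ and signs $(\eps_j)_{j=1}^\infty$ for which the means $\frac1k\sum_{j=1}^k\eps_jx_{n_j}$ converge in norm. This property passes to subspaces and to isomorphic spaces.

We refer to \cite{Br}, Section 2, for the definition of asymptotic uniform smoothness. We only need that $c_0$ has this property, together with the next result. Its first item is Corollary 3.2 of \cite{Br}. Its second item is proved in \cite{GLZ}, Section 3.3, following \cite{GKL}. It is stated there for spaces with Lipschitz equivalent nets, which covers coarsely equivalent Banach spaces.

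\begin{thm}\label{aus}
Let $X$ be an asymptotically uniformly smooth Banach space.
\begin{enumerate}[(i)]
\item $X$ has the alternating Banach-Saks property.
\item Every Banach space coarsely equivalent to $X$ has an equivalent asymptotically uniformly smooth norm.
\end{enumerate}
\end{thm}

\section{Signed sums and spaces of chains.}\label{secchains}

In this section, we construct splittings of $C(\Delta)$ in spaces of continuous functions on countable compact sets. The Lipschitz constants will not depend on the accuracy $\eps$. Only the height of the compact set will.

For $s\in\Delta$ and $m\geq0$, the \emph{cylinder of level $m$} containing $s$ is
$$I_m(s)=\{t\in\Delta\mid t_i=s_i\text{ for all }i\leq m\}.$$
Let $\mathcal D$ be the countable set of all cylinders of level at least $1$. A \emph{chain} is a finite subset of $\mathcal D$ which is totally ordered by inclusion. For $N\geq0$, let $\Ch_N$ be the set of chains with at most $N$ elements, including the empty chain. It is a countable closed subset of $\{0,1\}^{\mathcal D}$.

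Let $N\geq1$. A chain with $N$ elements is isolated in $\Ch_N$. A shorter chain is the limit of the chains obtained by appending to it one cylinder of large level. Hence
\begin{equation}\label{height}
\Ch_N'=\Ch_{N-1}.
\end{equation}

The group $\Delta$ acts on $\mathcal D$ by $I\mapsto sI$, and so it acts on $\Ch_N$. Whether a given cylinder belongs to $sc$ depends only on finitely many coordinates of $s$ and of $c$, so the action is jointly continuous. For $x\in C(\Delta)$ and $y\in C(\Ch_N)$, put
$$(R_sx)(t)=x(st)\ \ \text{ and }\ \ (R_sy)(c)=y(sc).$$
The operators $R_s$ are linear isometries. By compactness, $s\mapsto R_sy$ is norm continuous for each $y\in C(\Ch_N)$.

For $x\in C(\Delta)$ and $m\geq0$, let
$$\osc_m(x)=\max\{x(s)-x(t)\mid I_m(s)=I_m(t)\}.$$
This is a translation invariant seminorm with $\osc_m(x)\leq2\|x\|$, and $\osc_m(x)$ decreases to $0$ as $m\to\infty$.

Let $c=\{I_1\supsetneq\ldots\supsetneq I_l\}\in\Ch_N$, and let $m_j$ be the level of $I_j$. Put $I_0=\Delta$, $m_0=0$ and $m_{l+1}=\infty$, with the conventions $\infty-1=\infty$ and $\osc_\infty=0$. Define
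\begin{equation}\label{defsigma}
\sigma(x)(c)=\min_{0\leq j\leq l}\Big(\min_{I_j}x+\osc_{m_{j+1}-1}(x)\Big).
\end{equation}

\begin{lemma}\label{lemsigma}
Formula \eqref{defsigma} defines a positively homogeneous $3$-Lipschitz map $\sigma:C(\Delta)\to C(\Ch_N)$, and $\sigma(R_sx)=R_s\sigma(x)$ for all $s\in\Delta$ and all $x\in C(\Delta)$.
\end{lemma}

\begin{proof}
Each term in \eqref{defsigma} is a positively homogeneous $3$-Lipschitz function of $x$, hence so is their minimum. The identity $\sigma(R_sx)(c)=\sigma(x)(sc)$ holds because $\min_IR_sx=\min_{sI}x$ and $\osc_m(R_sx)=\osc_m(x)$.

It remains to see that $\sigma(x)$ is continuous. Fix $c$ as above and an integer $M\geq m_l$. The chains $c'$ which have the same cylinders of level at most $M$ as $c$ form a neighborhood of $c$. Such a chain consists of $c$ and possibly of further cylinders, which have level greater than $M$ and lie in $I_l$.

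Compare the terms of \eqref{defsigma} for $c$ and for $c'$. The terms with $j<l$ agree. The term $j=l$ equals $\min_{I_l}x$ for $c$, and it lies between $\min_{I_l}x$ and $\min_{I_l}x+\osc_M(x)$ for $c'$. The terms of $c'$ with $j>l$ are at least $\min_{I_l}x$. Therefore
$$\sigma(x)(c)\leq\sigma(x)(c')\leq\sigma(x)(c)+\osc_M(x),$$
and $\osc_M(x)\to0$ as $M\to\infty$.
\end{proof}

The next lemma is the estimate on signed sums mentioned in Section \ref{secintro}.

\begin{lemma}\label{sums}
Let $k\in\N$ and $N=2k^2$. For all $x_1,\ldots,x_k\in C(\Delta)$ and all $\eps_1,\ldots,\eps_k\in\{-1,1\}$, we have
$$\Big\|\sum_{i=1}^k\eps_ix_i\Big\|\leq\Big\|\sum_{i=1}^k\eps_i\sigma(x_i)\Big\|+\frac1k\sum_{i=1}^k\|x_i\|.$$
\end{lemma}

\begin{proof}
Fix $s\in\Delta$. It suffices to find $c\in\Ch_N$ such that
\begin{equation}\label{interp}
x_i(s)-\frac{\|x_i\|}{k}\leq\sigma(x_i)(c)\leq x_i(s),\ \ \text{ for all }\ \ i\leq k.
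\end{equation}
For $1\leq i\leq k$ and $1\leq r\leq2k$, let $m(i,r)$ be the least $m\geq0$ with $\osc_m(x_i)\leq r\|x_i\|/k$. Let $m_1<\ldots<m_l$ list the positive numbers of this form, so $l\leq N$. Let $c=\{I_{m_1}(s),\ldots,I_{m_l}(s)\}$.

Fix $i\leq k$. The term $j=l$ in \eqref{defsigma} is at most $x_i(s)$, which gives the upper bound in \eqref{interp}.

For the lower bound, fix $0\leq j\leq l$, and let $r$ be the least positive integer with $\osc_{m_{j+1}-1}(x_i)\leq r\|x_i\|/k$. Then $r\leq2k$ and $m(i,r)<m_{j+1}$. Since $m(i,r)$ is one of $m_0,\ldots,m_l$, we get $m(i,r)\leq m_j$. By this and the minimality of $r$,
$$\osc_{m_j}(x_i)\leq\frac{r\|x_i\|}{k}\leq\osc_{m_{j+1}-1}(x_i)+\frac{\|x_i\|}{k}.$$
As $\min_{I_{m_j}(s)}x_i\geq x_i(s)-\osc_{m_j}(x_i)$, the $j$-th term in \eqref{defsigma} is at least $x_i(s)-\|x_i\|/k$. This proves \eqref{interp}.
\end{proof}

\begin{prop}\label{propsplit}
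Let $k\geq2$ and $N=2k^2$. Then $C(\Delta)$ has a $(3,\frac{2}{k-1})$-splitting in $C(\Ch_N)$.
\end{prop}

\begin{proof}
We keep the map $\sigma$ and construct $\pi$. For $0\leq n\leq k$ and $y\in C(\Ch_N)$, let
$$p_n(y)=\sup\Big\{\sum_{i=1}^n\eps_ix_i(\one)-\frac1k\sum_{i=1}^n\|x_i\|-\Big\|y-\sum_{i=1}^n\eps_i\sigma(x_i)\Big\|\Big\},$$
the supremum being over all $x_1,\ldots,x_n\in C(\Delta)$ and all signs $\eps_1,\ldots,\eps_n$. Taking every $x_i=0$ gives $p_n(y)\geq-\|y\|$. Lemma \ref{sums}, with $x_{n+1}=\ldots=x_k=0$, gives $p_n(y)\leq\|y\|$. So
\begin{equation}\label{pbound}
|p_n(y)|\leq\|y\|.
\end{equation}
Also, $p_n$ is $1$-Lipschitz and positively homogeneous.

Let $x\in C(\Delta)$ and $0\leq n<k$. Appending $x$, with either sign, to a family which competes for $p_n(y)$, we see that
$$p_{n+1}(y\pm\sigma(x))\geq p_n(y)\pm x(\one)-\frac{\|x\|}{k}.$$
Use this with the plus sign at $y$, and with the minus sign at $y+\sigma(x)$. For $1\leq n\leq k-1$, we obtain
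$$p_{n-1}(y)-\frac{\|x\|}{k}\leq p_n(y+\sigma(x))-x(\one)\leq p_{n+1}(y)+\frac{\|x\|}{k}.$$
Let $p=\frac1{k-1}\sum_{n=1}^{k-1}p_n$. Subtract $p_n(y)$ from these inequalities and average over $n$. The outer sums telescope, so \eqref{pbound} yields
\begin{equation}\label{scalar}
|p(y+\sigma(x))-p(y)-x(\one)|\leq\frac{2\|y\|}{k-1}+\frac{\|x\|}{k}.
\end{equation}

Now define
$$\pi(y)(s)=p(R_sy),\ \ \text{ for }\ \ y\in C(\Ch_N)\ \text{ and }\ s\in\Delta.$$
Since $s\mapsto R_sy$ is norm continuous and $p$ is $1$-Lipschitz, $\pi(y)$ belongs to $C(\Delta)$. The map $\pi$ is $1$-Lipschitz and positively homogeneous. By Lemma \ref{lemsigma},
$$\pi(y+\sigma(x))(s)-\pi(y)(s)-x(s)=p(R_sy+\sigma(R_sx))-p(R_sy)-(R_sx)(\one).$$
Applying \eqref{scalar} to $R_sy$ and $R_sx$ gives \eqref{splitting} with $\eps=2/(k-1)$.
\end{proof}

\section{Absorbing a direct summand.}\label{secabsorb}

This section is devoted to Theorem \ref{absorb}. We first remove the error in \eqref{splitting} by infinitely many successive corrections. The resulting exact identity allows us to shift $X$ into a $c_0$-sum, which gives a family of homogeneous bijections depending on a parameter $t\geq1$. Their estimates improve as $t$ grows, and we use larger values of $t$ on larger spheres.

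Throughout, $(\kappa_k)_{k=1}^\infty$ is a nonincreasing sequence in $(0,1]$. It will be chosen at the very end, and no constant below depends on it.

Let $C\geq1$. A family $(F_t)_{t\geq1}$ of positively homogeneous maps from a Banach space $U$ to a Banach space $V$ is called \emph{$C$-controlled} if $\|F_t(u)\|\leq C\|u\|$ for all $t$ and $u$, and
\begin{equation}\label{controlled}
\|F_t(u)-F_{t'}(u')\|\leq C^k\big(\|u-u'\|+|t-t'|\big)+C\kappa_k2^{-t},
\end{equation}
for all $k\in\N$, all $u,u'\in B_U$, and all $t,t'\geq1$ with $|t-t'|\leq1$.

\begin{lemma}\label{gluing}
Let $h_t:U\to V$, $t\geq1$, be bijections such that $(h_t)_{t\geq1}$ and $(h_t^{-1})_{t\geq1}$ are $C$-controlled. Put $D=9C^2$. There is a bijection $H:U\to V$ such that
$$\max\{\omega_H(\delta),\omega_{H^{-1}}(\delta)\}\leq D^k\delta+D\kappa_k,$$
for all $\delta>0$ and all $k\in\N$.
\end{lemma}

\begin{proof}
For $r>0$, let $t(r)=1+\max\{0,\log_2r\}$. Put $H(0)=0$ and
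$$H(ru)=r\,\frac{h_{t(r)}(u)}{\|h_{t(r)}(u)\|},\ \ \text{ for }\ \ r>0\ \text{ and }\ \|u\|=1.$$
Then $H$ preserves norms. By positive homogeneity, it is a bijection whose inverse is given by the same formula with $h_t^{-1}$ in place of $h_t$. So it is enough to estimate $H$.

Let $u,u'$ be unit vectors, $r\geq r'\geq0$, and $\delta=\|ru-r'u'\|>0$. Note that $r-r'\leq\delta$. If $r>2r'$, then
$$\|H(ru)-H(r'u')\|\leq r+r'\leq3(r-r')\leq3\delta.$$
Assume $r\leq2r'$, and write $t=t(r)$ and $t'=t(r')$. Then $|t-t'|\leq1$ and
$$r'\|u-u'\|\leq2\delta,\qquad r'|t-t'|\leq\frac{r-r'}{\ln2}\leq2\delta,\qquad r'2^{-t}\leq1.$$
We have $\|h_t(u)\|\geq1/C$, because $\|h_t^{-1}(v)\|\leq C\|v\|$ for all $v$. Recall also that $\big\|\frac a{\|a\|}-\frac b{\|b\|}\big\|\leq2\frac{\|a-b\|}{\|a\|}$ for nonzero vectors $a$ and $b$. Hence, by \eqref{controlled},
\begin{align*}
\|H(ru)-H(r'u')\|&\leq\delta+2Cr'\|h_t(u)-h_{t'}(u')\|\\
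&\leq\delta+8C^{k+1}\delta+2C^2\kappa_k\leq D^k\delta+D\kappa_k.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{exact}
Assume that $X$ has a $(\Lambda,\eps)$-splitting in $Y$ for every $\eps>0$. Let $Z=c_0(Y)$ and $C=(12\Lambda^2)^3$. There are positively homogeneous maps $\Pi_t:Z\to X$ and $T_t,S_t:X\oplus Z\to Z$, for $t\geq1$, with the following properties.
\begin{enumerate}[(i)]
\item $\|\Pi_t(z)-\Pi_{t'}(z')\|\leq3\Lambda(\|z-z'\|+|t-t'|)$, for all $z,z'\in B_Z$ and all $t,t'\geq1$.
\item For each $t$ and each $x\in X$, the maps $T_t(x,\cdot)$ and $S_t(x,\cdot)$ are mutually inverse bijections of $Z$.
\item $\Pi_t(T_t(x,z))=\Pi_t(z)+x$, for all $t$, $x$ and $z$.
\item The families $(T_t)_{t\geq1}$ and $(S_t)_{t\geq1}$ are $C$-controlled.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $n\in\N$, pick a $(\Lambda,\eps_n)$-splitting $(\sigma_n,\pi_n)$, where $\eps_n=\kappa_n2^{-n}/(10\Lambda)$. For $t\geq1$, let
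$$w_n=w_n(t)=2^{-|n-t|}\ \ \text{ and }\ \ a_n=a_n(t)=\min\{1,\max\{0,n+1-t\}\}.$$
For $z=(z_n)_{n=1}^\infty\in Z$, define
$$\Pi_t(z)=\sum_{n=1}^\infty w_n(t)\pi_n(z_n).$$
We have $\sum_nw_n(t)\leq3$, and $|w_n'(t)|\leq w_n(t)$ for $t\neq n$. Hence $\sum_n|w_n(t)-w_n(t')|\leq3|t-t'|$, and (i) follows.

Fix $t\geq1$ and $x\in X$. Consider the following relations between sequences $(z_n)$, $(\tilde z_n)$ in $Y$ and $(r_n)$, $(v_n)$ in $X$:
\begin{equation}\label{recursion}
\begin{aligned}
r_1&=x,&\qquad v_n&=\frac{a_n}{w_n}\,r_n,\\
\tilde z_n&=z_n+\sigma_n(v_n),&\qquad r_{n+1}&=r_n-w_n\big(\pi_n(\tilde z_n)-\pi_n(z_n)\big).
\end{aligned}
\end{equation}
Here $r_n$ is the part of $x$ which the first $n-1$ coordinates have not yet accounted for. Either of the sequences $z$ and $\tilde z$ may be prescribed arbitrarily, and then \eqref{recursion} determines the other three sequences by recursion on $n$. We write $\tilde z=T_t(x,z)$ and $z=S_t(x,\tilde z)$. So $T_t(x,\cdot)$ and $S_t(x,\cdot)$ are mutually inverse bijections of $Y^\N$, and $T_t$ and $S_t$ are positively homogeneous.

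We treat the two maps together. Let $u=(x,z)\in X\oplus Z$ in the case of $T_t$, and let $u=(x,\tilde z)\in X\oplus Z$ in the case of $S_t$. Put
$$d_n=\pi_n(\tilde z_n)-\pi_n(z_n)-v_n,$$
so that $r_{n+1}=(1-a_n)r_n-w_nd_n$. Write $t=m+\lambda$, with $m\in\N$ and $\lambda\in[0,1]$. Then $a_n=0$ for $n<m$, $a_m=1-\lambda$, and $a_n=1$ for $n>m$. Therefore $v_n=d_n=0$ for $n<m$, and
\begin{equation}\label{formulas}
\begin{aligned}
v_m&=(1-\lambda)2^\lambda x,\\
v_{m+1}&=\lambda2^{1-\lambda}x-2^{1-2\lambda}d_m,\\
v_{n+1}&=-2d_n,\qquad\text{for }n\geq m+1.
\end{aligned}
\end{equation}
The two coefficients of $x$ in \eqref{formulas} lie in $[0,1]$ and are $2$-Lipschitz functions of $\lambda$.\\

\textbf{Claim 1:} $\|v_n\|\leq2\|u\|$ and $\|d_n\|\leq\kappa_n2^{-n-1}\|u\|$, for all $n\in\N$.\\

The first inequality holds for $n\leq m$. Suppose that it holds for some $n\geq m$. In both cases we have $\|z_n\|\leq\|u\|+\Lambda\|v_n\|$. So \eqref{splitting} gives
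$$\|d_n\|\leq\eps_n(\|z_n\|+\|v_n\|)\leq5\Lambda\eps_n\|u\|=\kappa_n2^{-n-1}\|u\|.$$
By \eqref{formulas}, $\|v_{n+1}\|\leq\|x\|+2\|d_n\|\leq2\|u\|$. The claim follows by induction.

By Claim 1 and \eqref{formulas}, $v_n\to0$. Thus $\tilde z-z\in Z$, which proves (ii), and both $\|T_t(u)\|$ and $\|S_t(u)\|$ are at most $(1+2\Lambda)\|u\|$. Moreover, $r_n=w_nv_n\to0$ for $n>m$, so
$$\Pi_t(\tilde z)-\Pi_t(z)=\sum_{n=1}^\infty(r_n-r_{n+1})=x.$$
This is (iii).

To prove (iv), fix $m\in\N$ and regard $v_n$ and $d_n$ as functions of $(t,u)$ on the set $[m,m+1]\times B_{X\oplus Z}$, with the metric $|t-t'|+\|u-u'\|$. Let $B=12\Lambda^2$.\\

\textbf{Claim 2:} $\Lip(v_n)\leq B^{n-m+1}$, for all $n\geq m$.\\

We have $\Lip(v_m)\leq2$. In the case of $T_t$,
$$d_n=\pi_n(z_n+\sigma_n(v_n))-\pi_n(z_n)-v_n,$$
and in the case of $S_t$,
$$d_n=\pi_n(\tilde z_n)-\pi_n(\tilde z_n-\sigma_n(v_n))-v_n.$$
In both cases, $\Lip(d_n)\leq2\Lambda+2\Lambda^2\Lip(v_n)$. The function $2^{1-2\lambda}$ is $3$-Lipschitz and bounded by $2$, and $\|d_m\|\leq1/2$. So, for all $n\geq m$, \eqref{formulas} gives
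$$\Lip(v_{n+1})\leq4+2\Lip(d_n)\leq4+4\Lambda+4\Lambda^2\Lip(v_n).$$
The claim follows by induction.

Let $F_t$ denote either $T_t$ or $S_t$, and fix $k\in\N$. For the coordinates $n\leq m+k$ we use Claim 2. For $n>m+k$, Claim 1 and \eqref{formulas} give
$$\|v_n\|\leq\kappa_{n-1}2^{-(n-1)}\leq\kappa_k2^{-m-1}.$$
Since $1+\Lambda B^{k+1}\leq B^{3k}=C^k$, we obtain
\begin{equation}\label{onecell}
\|F_t(u)-F_{t'}(u')\|\leq C^k\big(\|u-u'\|+|t-t'|\big)+\Lambda\kappa_k2^{-m},
\end{equation}
for all $t,t'\in[m,m+1]$ and all $u,u'\in B_{X\oplus Z}$. Here $2^{-m}\leq2\cdot2^{-t}$, so \eqref{controlled} holds for such $t$ and $t'$.

If $|t-t'|\leq1$ and an integer $q$ lies strictly between $t$ and $t'$, apply \eqref{onecell} twice, passing through $(q,u)$. The two additive terms sum to $3\Lambda\kappa_k2^{-q}\leq6\Lambda\kappa_k2^{-t}$. So \eqref{controlled} holds in this case too, and (iv) is proved.
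\end{proof}

\begin{proof}[Proof of Theorem \ref{absorb}]
Let $Z$, $C$, $\Pi_t$, $T_t$ and $S_t$ be as in Lemma \ref{exact}. Let $U=X\oplus c_0(Z)$ and $V=c_0(Z)$. These spaces are isometric to $X\oplus c_0(Y)$ and $c_0(Y)$, respectively. Fix $t\geq1$.

For $u=(x,(y^j)_{j=1}^\infty)\in U$, put $x^0=x$ and $x^j=\Pi_t(y^j)$ for $j\geq1$, and define
$$h_t(u)=\big(T_t(x^{j-1}-x^j,\,y^j)\big)_{j=1}^\infty.$$
For $v=(z^j)_{j=1}^\infty\in V$, put $\xi^{j-1}=\Pi_t(z^j)$ for $j\geq1$, and define
$$g_t(v)=\Big(\xi^0,\big(S_t(\xi^{j-1}-\xi^j,\,z^j)\big)_{j=1}^\infty\Big).$$
The sequences $(x^j)$ and $(\xi^j)$ tend to $0$. As $\|T_t(a)\|$ and $\|S_t(a)\|$ are at most $C\|a\|$, we see that $h_t$ maps $U$ into $V$ and $g_t$ maps $V$ into $U$. Both maps are positively homogeneous.

If $v=h_t(u)$, then Lemma \ref{exact}(iii) gives
$$\xi^{j-1}=\Pi_t(y^j)+x^{j-1}-x^j=x^{j-1},$$
for all $j\geq1$. So $g_t(v)=u$, by Lemma \ref{exact}(ii). Conversely, if $u=g_t(v)$, then $x^0=\xi^0$ and, by Lemma \ref{exact}(ii) and (iii),
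$$x^j=\Pi_t(z^j)-(\xi^{j-1}-\xi^j)=\xi^j,$$
for all $j\geq1$. So $h_t(u)=v$. Hence $h_t$ is a bijection and $h_t^{-1}=g_t$.

For each $j$, the map $(t,u)\mapsto(x^{j-1}-x^j,y^j)$ is $6\Lambda$-Lipschitz and bounded by $6\Lambda$ on $[1,\infty)\times B_U$, by Lemma \ref{exact}(i). Divide it by $6\Lambda$, apply \eqref{controlled} to $T_t$, and take the supremum over $j$. By homogeneity, this shows that $(h_t)_{t\geq1}$ is $12\Lambda C$-controlled. The same argument, together with Lemma \ref{exact}(i) for the coordinate $\xi^0$, shows that $(g_t)_{t\geq1}$ is $12\Lambda C$-controlled.

By Lemma \ref{gluing}, there is a bijection $H:U\to V$ such that the function $\Omega=\max\{\omega_H,\omega_{H^{-1}}\}$ satisfies
$$\Omega(\delta)\leq D^k\delta+D\kappa_k,$$
for all $\delta>0$ and all $k\in\N$, where $D=9(12\Lambda C)^2$ depends only on $\Lambda$.

Finally, given a gauge $\varphi$, choose $1\geq\kappa_1>\kappa_2>\ldots$ tending to $0$, with $\varphi(\kappa_k)\geq D^k$ for all $k$. If $\delta>\kappa_1$, then $\Omega(\delta)\leq2D\delta$. If $\kappa_{k+1}<\delta\leq\kappa_k$, then
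$$\Omega(\delta)\leq D^{k+1}\delta+D\kappa_{k+1}\leq2D^{k+1}\delta\leq2D\delta\varphi(\delta).$$
So $\Omega(\delta)\leq2D\delta\varphi(\delta)$ for all $\delta>0$. For $\varphi(\delta)=\max\{1,\delta^{-1/2}\}$, the map $H$ is a uniform homeomorphism.
\end{proof}

\section{Classification of $C(K)$-spaces.}\label{secclass}

We can now put the previous two sections together.

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y=(\oplus_{N=1}^\infty C(\Ch_N))_{c_0}$. Each $C(\Ch_N)$ is $1$-complemented in $Y$. Composing the maps of Proposition \ref{propsplit} with the corresponding inclusion and projection, we see that $C(\Delta)$ has a $(3,\eps)$-splitting in $Y$ for every $\eps>0$. So Theorem \ref{absorb} applies to $X=C(\Delta)$ and $Y$, with $\Lambda=3$.

Let $M$ be the one-point compactification of the disjoint union of countably infinitely many copies of each $\Ch_N$. Then $c_0(Y)$ is isometric to the hyperplane of $C(M)$ formed by the functions which vanish at the point at infinity. By \eqref{height}, $M^{(\omega)}$ consists of that point alone, so $M$ is homeomorphic to $[0,\omega^\omega]$. As $c_0(Y)$ contains a complemented copy of $c_0$, we get
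$$c_0(Y)\cong c_0(Y)\oplus\R\cong C(\omega^\omega).$$
By Proposition \ref{linear}(iii), $C(\Delta)\oplus c_0(Y)\cong C[0,1]$.

Fix these two isomorphisms, and let $A\geq1$ bound their norms and the norms of their inverses. Composing them with the map $H^{-1}$ from Theorem \ref{absorb}, we obtain a bijection $f:C(\omega^\omega)\to C[0,1]$ with
$$\max\{\omega_f(t),\omega_{f^{-1}}(t)\}\leq A^2Ct\varphi(At)\leq A^2Ct\varphi(t),$$
for all $t>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corabsorb}]
Write $E\cong E_0\oplus C(\omega^\omega)$. By Proposition \ref{linear}(ii), $C(\omega^\omega)$ is isomorphic to its square, so $E\cong E\oplus C(\omega^\omega)$. By Theorem \ref{main}, this space is uniformly homeomorphic to $E\oplus C[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
If $K^{(\omega)}=\emptyset$, then $C(K)\cong c_0$, so $C(K)$ has the alternating Banach-Saks property, by Theorem \ref{aus}(i).

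If $K^{(\omega)}\neq\emptyset$, then $C(K)$ contains a copy of $C(\omega^\omega)$, and J. Schreier's example \cite{S} shows that it fails this property. We recall the argument. The family $\mathcal S$ consisting of the empty set and of all finite $F\subset\N$ with $|F|\leq\min F$ is homeomorphic to $[0,\omega^\omega]$. Let $x_n\in C(\mathcal S)$ be the indicator function of $\{F\mid n\in F\}$. Given $n_1<\ldots<n_{2k}$ and signs $\eps_1,\ldots,\eps_{2k}$, at least $k/2$ of the numbers $n_{k+1},\ldots,n_{2k}$ carry the same sign, and they form a member of $\mathcal S$. Hence
$$\Big\|\frac1{2k}\sum_{j=1}^{2k}\eps_jx_{n_j}\Big\|\geq\frac14.$$
Along any subsequence these means tend to $0$ pointwise, so they do not converge in norm. This proves that (iii) and (iv) are equivalent.

Assume (iv). If both derivatives are empty, then $C(K)\cong C(L)\cong c_0$. If both are nonempty, then Proposition \ref{linear}(ii) and Corollary \ref{corabsorb} show that $C(K)$ is uniformly homeomorphic to $C(K)\oplus C[0,1]$. The latter space is isomorphic to $C[0,1]$, by Proposition \ref{linear}(iii). The same holds for $C(L)$, so (i) follows.

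Clearly, (i) implies (ii). Finally, assume (ii), and suppose that $K^{(\omega)}=\emptyset$. Then $C(L)$ is coarsely equivalent to $c_0$. By the two parts of Theorem \ref{aus}, $C(L)$ has the alternating Banach-Saks property, so $L^{(\omega)}=\emptyset$. By symmetry, (iv) holds.
\end{proof}

If $E$ is a complemented subspace of $C[0,1]$, then $E\oplus C[0,1]\cong C[0,1]$, by Pe\l czy\'nski's decomposition method. So, by Corollary \ref{corabsorb}, $E$ is uniformly homeomorphic to $C[0,1]$ as soon as it contains a complemented copy of $C(\omega^\omega)$. We do not know whether Theorem \ref{classification} extends to all complemented subspaces.

\begin{problem}
Is every infinite dimensional complemented subspace of $C[0,1]$ uniformly homeomorphic either to $c_0$ or to $C[0,1]$?
\end{problem}

\end{document}
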